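\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\wt}{\widetilde}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Res}{Res}

\newtheorem{thm}{Theorem}[section]
\newtheorem{mydef}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title{Whitham theory in the zero-dispersion limit for non-integrable Benjamin--Ono equations on the torus}
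\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-30pt}

\begin{abstract}
We determine the zero-dispersion limit of the Benjamin--Ono equation on the torus in the presence of a variable current, an external force and a nonlocal force such as rotation. These terms have size one and destroy the conservation of the Lax spectrum. For all bounded initial data and all times, the weak limit is given by a Vlasov equation. For data of bounded variation, we also prove that the solution is locally a multi-phase wave whose parameters follow the Whitham equations, after any number of breakings. The proof rests on a kinetic equation for the local density of Lax eigenvalues, and on a rigidity theorem which recovers the oscillations of a potential from this density.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the limit $\eps\to0$ for the equation
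\begin{equation}\tag{pBO-$\eps$}\label{eq:bo}
\partial_tu=\partial_x\big(\eps|\partial_x|u-u^2-bu\big)+V+K*u+r^\eps
\end{equation}
on the torus $\T=\R/2\pi\Z$. The current $b$ and the force $V$ belong to $\cC([0,T],\cC^\infty(\T))$, the kernel $K$ has bounded variation on $\T$, and $r^\eps$ is a remainder. All these functions are real valued. The time $T>0$ is arbitrary, and no smallness is assumed on $b,V,K$. Integrals on tori are taken with respect to the Lebesgue measure of total mass one, and $\|\cdot\|$ is the norm of $L^2(\T)$.

When $b=V=K=r^\eps=0$, this is the Benjamin--Ono equation, which is completely integrable. After the breaking time of Burgers' equation, its solutions develop oscillations of wavelength $\eps$. Whitham's theory~\cite{Whitham} predicts that such oscillations are modulated wave trains. The prediction also applies to equations which are not integrable, but its proofs past the breaking time have relied on solving the equation exactly. We prove it for~\eqref{eq:bo}, for which no Lax pair and no solution formula are known.

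\subsection{Zero-dispersion limit beyond integrability}

Throughout the paper $0<\eps\le1$. A \emph{family of solutions} is a family of real solutions $u^\eps\in\cC^1([0,T],\cC^\infty(\T))$ to~\eqref{eq:bo} such that
\begin{equation}\label{eq:hyp}
\sup_\eps\|u^\eps(0)\|<\infty,\qquad \lim_{\eps\to0}\int_0^T\|r^\eps(t)\|\dd t=0.
\end{equation}
For $r^\eps=0$, and in the examples below, every smooth initial datum gives rise to a smooth solution on $[0,T]$, see Appendix~\ref{app}. The limit is described by a density on the cylinder $\T\times\R$.

\begin{mydef}[Vlasov system]
A measurable function $\chi:\T\times\R\to[0,1]$ is admissible if $\wt\chi(x,\eta):=\chi(x,\eta)-\un_{\eta<0}$ has compact support. A solution to the Vlasov system is a weak-$*$ continuous family $(\chi(t))_{0\le t\le T}$ of admissible functions, with $\wt\chi(t)$ supported in a fixed compact set, such that in the sense of distributions
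\begin{equation}\label{eq:vlasov}
\partial_t\chi+(2\eta+b)\partial_x\chi+(V+K*\bar u-\eta\partial_xb)\partial_\eta\chi=0,
\qquad \bar u=\int_\R\wt\chi\dd\eta.
\end{equation}
\end{mydef}

\begin{thm}[Weak limit]\label{thm:weak}
Let $u_0\in L^\infty(\T)$, and let $u^\eps$ be a family of solutions with $u^\eps(0)\to u_0$ in $L^2(\T)$. The Vlasov system has a unique solution with $\chi(0)=\un_{\eta<u_0(x)}$, and
\[
u^\eps(t)\rightharpoonup\bar u(t)\quad\text{in }L^2(\T),\text{ uniformly for }t\in[0,T].
\]
The function $\chi(t)$ is the indicator function of the image of $\{\eta<u_0(x)\}$ by the locally bi-Lipschitz flow of
\begin{equation}\label{eq:char}
\dot x=2\eta+b,\qquad \dot\eta=V+K*\bar u-\eta\partial_xb.
\end{equation}
\end{thm}

Assume now that $u_0$ has bounded variation. Its graph, completed by vertical segments at the jumps, is a Lipschitz curve. So is the image of this curve by the flow. By the area formula, for every $t$, almost every vertical line meets this image at finitely many points. Hence for almost every $x$ there are $P=P(t,x)\ge0$ and $\beta(t,x)=(\beta_0<\dots<\beta_{2P})$ such that
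\begin{equation}\label{eq:bands}
\chi(t,x,\cdot)=\un_{E_\beta},\qquad E_\beta:=(-\infty,\beta_0]\cup[\beta_1,\beta_2]\cup\dots\cup[\beta_{2P-1},\beta_{2P}].
\end{equation}
In any region where they are $\cC^1$, the branches $\beta_i$ solve the Whitham equations
\begin{equation}\label{eq:whitham}
\partial_t\beta_i+\partial_x(\beta_i^2+b\beta_i)=V+K*\bar u,\qquad \bar u=\sum_{i=0}^{2P}(-1)^i\beta_i.
\end{equation}
System~\eqref{eq:vlasov} also prescribes how branches are created and destroyed.

The oscillations are described by the multi-phase waves of Dobrokhotov and Krichever~\cite{DK}, which we write in the following form. Given $\beta_0<\dots<\beta_{2P}$, set
\begin{equation}\label{eq:Hbeta}
H_\beta(z):=\frac{\prod_{j=1}^P(z-\beta_{2j-1})}{\prod_{j=0}^P(z-\beta_{2j})}=\sum_{j=0}^P\frac{\mu_j}{z-\beta_{2j}},
\qquad \mu_j':=-H_\beta'(\beta_{2j-1}),\qquad c_\beta:=\sum_{i=0}^{2P}(-1)^i\beta_i.
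\end{equation}
The numbers $\mu_j$ and $\mu'_j$ are positive. The wave numbers $k\in\R^P$ and the frequencies $\omega\in\R^P$ are
\[
k_j:=\beta_{2j}-\beta_{2j-1},\qquad \omega_j:=\beta_{2j}^2-\beta_{2j-1}^2.
\]

\begin{mydef}[Multi-phase profile]
For $\theta\in\T^P$, let $(\Phi_0,\dots,\Phi_P)$ solve the linear system
\begin{equation}\label{eq:system}
\sum_{l=0}^P\Phi_l=1,\qquad
\frac1{\sqrt{\mu_j'}}\sum_{l=0}^P\frac{\Phi_l}{\beta_{2j-1}-\beta_{2l}}+e^{i\theta_j}\frac{\Phi_j}{\sqrt{\mu_j}}=0,\quad 1\le j\le P.
\end{equation}
We define $U_\beta(\theta):=2\Re\sum_{l=0}^P\beta_{2l}\Phi_l-c_\beta$.
\end{mydef}

Lemma~\ref{lem:DK} shows that this system is invertible, and that $U_\beta(\theta+ky-\omega s)$ solves the Benjamin--Ono equation with $\eps=1$ in the variables $(s,y)$. For $P=0$ we have $U_\beta=\beta_0$. For $P=1$ we get the periodic wave
\[
U_\beta(\theta)=\beta_0+(\beta_2-\beta_1)\frac{1-q^2}{1+q^2-2q\cos\theta},\qquad q=\sqrt{\frac{\beta_1-\beta_0}{\beta_2-\beta_0}}.
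\]
We can now state the main theorem.

\begin{thm}[Validity of Whitham's theory]\label{thm:main}
Let $u_0$ have bounded variation, and let $u^\eps$ be a family of solutions with $u^\eps(0)\to u_0$ in $L^2(\T)$. For every $t\in(0,T)$ and every $Y>0$,
\[
\lim_{\eps\to0}\int_\T\ \inf_{\theta\in\T^P}\int_{-Y}^Y\!\int_{-Y}^Y\big|u^\eps(t+\eps s,x+\eps y)-U_\beta\big(\theta+k(y-bs)-\omega s\big)\big|^2\dd y\dd s\dd x=0,
\]
where $P,\beta,k,\omega$ and $b$ are evaluated at $(t,x)$.
\end{thm}

There is no bound on the number of phases, no assumption on the caustics and no non-resonance condition. Resonances only matter when one computes averages. We call $(t,x)$ \emph{non-resonant} if no $n\in\Z^P\setminus\{0\}$ satisfies $n\cdot k=n\cdot\omega=0$. Since the speeds $\omega_j/k_j$ are distinct, every point with $P\le2$ is non-resonant.

\begin{cor}[Strong convergence and Young measure]\label{cor:young}
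Make the assumptions of Theorem~\ref{thm:main}.
\begin{enumerate}
\item For every $t\in[0,T]$, $u^\eps(t)^2\rightharpoonup\sum_i(-1)^i\beta_i^2$ in $L^1(\T)$, and $u^\eps(t)\to\beta_0$ strongly in $L^2$ on the set $\{x\mid P(t,x)=0\}$.
\item For every bounded Lipschitz function $G$, $G(u^\eps)$ converges weak-$*$ to $\int_{\T^P}G(U_\beta(\theta))\dd\theta$ on the non-resonant subset of $(0,T)\times\T$.
\end{enumerate}
\end{cor}

\paragraph{Examples}
\begin{itemize}
\item (Rotation) For solutions with zero mean, a sawtooth kernel gives $K*u=\gamma\partial_x^{-1}u$. This is the rotation-modified Benjamin--Ono equation for internal waves~\cite{Grimshaw}. Its zero-dispersion limit is a water-bag solution to the Vlasov--Poisson system.
\item (External force) Let $u_0=0$, $b=K=0$ and $V=-\sin x$. Then~\eqref{eq:char} is a pendulum, which winds the graph of $u_0$ into a spiral. All the gaps of the Lax operator are closed at $t=0$, so the whole dispersive shock is due to the term which breaks integrability.
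\item (Random force) Consider a force $\partial_tW$ with $W\in\cC([0,T],\cC^\infty(\T))$, for instance a noise which is white in time. Then $u-W$ solves~\eqref{eq:bo} with $b=2W$, $V=-\partial_x(W^2)$ and $r^\eps=\eps\partial_x|\partial_x|W$. The theorems apply path by path.
\item (Other dispersions) The remainder allows us to replace $|\partial_x|$ by any real even multiplier with symbol $|n|+O(1/|n|)$, such as the symbol $\sqrt{1+n^2}$ of Smith's equation~\cite{Smith}.
\end{itemize}

\paragraph{The integrable Benjamin--Ono equation}
The alternating sum of branches was found by Miller and Xu~\cite{MX} on the line. On the torus, Gassot~\cite{Gassot1,Gassot2} derived it from the asymptotics of the Lax eigenvalues, first for approximations of bell shaped data and then for even bell shaped data themselves. G\'erard's explicit formula~\cite{Gerard1} then gave the weak limit for general data on the line~\cite{Gerard2,Chen}, and it has been extended to the hierarchy~\cite{GH}. M{\ae}hlen~\cite{Maehlen} treated all bounded data on the torus, and wrote the limit in the kinetic form~\eqref{eq:vlasov} with $b=V=K=0$. Theorem~\ref{thm:weak} is therefore known in that case.

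The closest result to Theorem~\ref{thm:main} is due to Blackstone, Gassot, G\'erard and Miller~\cite{BGGM}. For rational data on the line, they obtain the multi-phase profile together with its phases. The behavior near caustics is studied in~\cite{BMM}, and~\cite{GGM} is a recent survey. All these works start from an exact representation of the solution, as do those on the KdV equation~\cite{LL,DVZ}.

\paragraph{Non-integrable equations}
Dispersive shocks for non-integrable equations of Benjamin--Ono type have been studied formally and numerically, see~\cite{MSKK,ENS}. In physics, generalized hydrodynamics predicts a kinetic equation for an integrable system placed in slowly varying fields~\cite{DY}. For the closely related Calogero particles, this equation is that of free particles~\cite{BKMC}. System~\eqref{eq:vlasov} agrees with these predictions. To our knowledge, Theorems~\ref{thm:weak} and~\ref{thm:main} give the first rigorous description of a zero-dispersion limit for all times after breaking, for general data, outside the integrable setting.

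Our results have two limitations. First, the phase shift $\theta$ is not determined. Second, at scale $\eps$ the equation must reduce to the Benjamin--Ono equation with a drift, and the perturbation must have the structure of~\eqref{eq:bo}. We do not treat a dispersion $|\partial_x|^\alpha$ with $\alpha\ne1$, nor a damping of size one.

\subsection{Local density of the Lax eigenvalues}

Let $L^2_+$ be the Hardy space of $\T$, $\Pi$ the Szeg\H{o} projector, $D=-i\partial_x$, and $T_uf=\Pi(uf)$. For real $u\in L^2(\T)$, the Lax operator $L_u(\eps)=\eps D-T_u$ is self-adjoint on $L^2_+$, with domain $H^1\cap L^2_+$ and compact resolvent. It is convenient to work with its opposite
\[
A=A_u:=T_u-\eps D.
\]
We denote by $\eta_0>\eta_1>\dots$ the eigenvalues of $A$, and by $(f_n)_{n\ge0}$ a corresponding orthonormal basis of eigenfunctions. The distribution of the $\eta_n$ is the subject of~\cite{Moll,Gassot2}. We also keep track of where the eigenfunctions are located.

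\begin{mydef}[Local density]
The local density of $u$ is the positive measure on $\T\times\R$
\[
\chi^\eps[u]:=\eps\sum_{n\ge0}|f_n(x)|^2\dd x\otimes\delta_{\eta_n},
\qquad\text{so that}\qquad
\iint a(x)\varphi(\eta)\dd\chi^\eps[u]=\eps\Tr\big(T_a\varphi(A)\big).
\]
\end{mydef}

Convergence of measures is understood against continuous functions with compact support. We identify a function $\chi$ with the measure $\chi\dd x\dd\eta$. The main theorem follows from the next two results. The first one also covers oscillating initial data, for which $\chi$ need not be an indicator function.

\begin{thm}[Kinetic equation]\label{thm:kinetic}
Let $u^\eps$ be a family of solutions such that $\chi^\eps[u^\eps(0)]$ converges to an admissible function $\chi_0$. The Vlasov system has a unique solution with $\chi(0)=\chi_0$, and this solution is transported by the flow of~\eqref{eq:char}. Uniformly for $t\in[0,T]$, we have $\chi^\eps[u^\eps(t)]\to\chi(t)$ and $u^\eps(t)\rightharpoonup\bar u(t)$.
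\end{thm}

The second one is an inverse spectral theorem, in which time plays no role. Let $L^2_*:=L^2(\R,\dd y/(1+y^2))$, with norm $\|\cdot\|_*$ and distance $\dist$. We consider the compact set
\[
\cM_\beta:=\{y\mapsto U_\beta(\theta+ky)\mid\theta\in\T^P\}\subset L^2_*.
\]

\begin{thm}[Rigidity]\label{thm:rigid}
Let $v^\eps\in L^2(\T)$ be real valued. Assume that $\chi^\eps[v^\eps]$ converges to an admissible function $\chi$, that $\chi(x,\cdot)=\un_{E_{\beta(x)}}$ is of the form~\eqref{eq:bands} for almost every $x$, and that $\|v^\eps\|^2\to\iint2\eta\wt\chi\dd x\dd\eta$. Then
\[
\lim_{\eps\to0}\int_\T\dist\big(v^\eps(x+\eps\,\cdot),\cM_{\beta(x)}\big)^2\dd x=0.
\]
\end{thm}

\subsection{Strategy of proof}

The formal derivation of the Whitham equations assumes that the solution is locally a multi-phase wave, and then averages the conservation laws. We proceed in the opposite order.

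The potential $u^\eps$ oscillates at scale $\eps$ and is only known to be bounded in $L^2$, so the usual semiclassical calculus does not apply to $A$. However, $A$ commutes with Toeplitz operators with smooth symbols, up to terms of norm $O(\eps)$ and terms of trace norm $O(1)$. The normalized trace $\eps\Tr$ sees neither of them. This gives a closed equation for the local density, with no averaging over the phases and hence no small divisors. The argument is analogous to the derivation of the Vlasov equation from the Hartree equation by Wigner measures~\cite{LP}.

Transport preserves indicator functions. Near a typical point, the eigenvalues therefore fill some bands with the maximal density and leave the gaps empty. To recover the potential, we compare $A$ with its compression to the orthogonal of the constants, which is unitarily equivalent to $A-\eps$. G\'erard and Kappeler~\cite{GK} obtain their trace formulas from the trace of this comparison. We use its integral kernel at distance $\eps y$ from the diagonal. The contribution of a full band then cancels, and this cancellation is the linear system~\eqref{eq:system}.

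\paragraph{Plan of the paper}
Section~\ref{sec:density} contains the properties of local densities which do not involve the equation. Theorems~\ref{thm:kinetic} and~\ref{thm:weak} are proven in Section~\ref{sec:kinetic}, and Theorem~\ref{thm:rigid} in Section~\ref{sec:rigid}. We deduce Theorem~\ref{thm:main} and its corollary in Section~\ref{sec:main}. Appendix~\ref{app} deals with the existence of solutions for fixed $\eps$.

\section{Limits of local densities}\label{sec:density}

In this section, potentials are real and lie in a bounded subset of $L^2(\T)$. Constants may depend on this subset, but not on $\eps$. We write $R(z)=R_u(z)=(z-A_u)^{-1}$ for $z\in\C\setminus\R$. The trace norm and the Hilbert--Schmidt norm are denoted by $\|\cdot\|_{\rm tr}$ and $\|\cdot\|_{\rm HS}$.

\subsection{Trace formulas}

We use the following results from~\cite[Sections~2 and~3]{GK}. They are stated there for $\eps=1$, and we apply them to $u/\eps$. Let $u\in L^2(\T)$ be real with mean $c$. The gaps $\gamma_n:=\eta_{n-1}-\eta_n-\eps$, $n\ge1$, are nonnegative. With $h_n:=\sum_{p>n}\gamma_p$, one has
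\begin{equation}\label{eq:trace}
\eta_n=c-n\eps+h_n,\qquad 2\eps\sum_{n\ge0}h_n=\|u-c\|^2,
\end{equation}
\begin{equation}\label{eq:product}
H(z):=\langle R(z)1|1\rangle=\frac1{z-\eta_0}\prod_{n\ge1}\Big(1-\frac{\gamma_n}{z-\eta_n}\Big).
\end{equation}
Since the eigenvalues are $\eps$-separated, for every interval $J$ we have
\begin{equation}\label{eq:mass}
\chi^\eps[u](\T\times J)\le|J|+\eps,\qquad \eps\|R(z)\|^2_{\rm HS}\le C_z.
\end{equation}
Thus local densities converge along subsequences, and the convergence extends to continuous test functions which are $O(\eta^{-2})$. We call $\eps\sum_n\delta_{\eta_n}$ the \emph{counting measure} of $u$. It is the marginal of $\chi^\eps[u]$ on $\R$.

\begin{lem}[Limits of counting measures]\label{lem:counting}
Assume that the counting measures of $v^\eps$ converge to $\nu$ as $\eps\to0$. Then the means of $v^\eps$ converge to some $c$. The functions $\sigma\mapsto h_{\lfloor\sigma/\eps\rfloor}$ converge almost everywhere on $(0,\infty)$ to a nonincreasing function $h\ge0$, with
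\[
c^2+2\int_0^\infty h\le\liminf\|v^\eps\|^2.
\]
The measure $\nu$ is the image of the Lebesgue measure on $(0,\infty)$ by $\sigma\mapsto c-\sigma+h(\sigma)$. If $\wt\nu:=\nu-\un_{\eta<0}\dd\eta$ has compact support, then $h$ vanishes for large $\sigma$, and
\begin{equation}\label{eq:moments}
\int\dd\wt\nu=c,\qquad\int2\eta\dd\wt\nu=c^2+2\int_0^\infty h.
\end{equation}
\end{lem}

\begin{proof}
By~\eqref{eq:trace}, the functions $h_{\lfloor\sigma/\eps\rfloor}$ are nonincreasing and bounded by $C/\sigma$. Helly's theorem and Fatou's lemma give $c$, $h$ and the inequality along a subsequence. The counting measure is the image of the Lebesgue measure by $\sigma\mapsto\eta_{\lfloor\sigma/\eps\rfloor}$, which gives the description of $\nu$. The measure $\nu$ determines the decreasing function $c-\sigma+h(\sigma)$ almost everywhere. As $h(\infty)=0$, it determines $c$ and $h$, so the whole sequence converges.

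If $\wt\nu$ has compact support, then $\nu((\eta,\infty))=\int\dd\wt\nu-\eta$ for $\eta$ near $-\infty$. Hence $c+h(\sigma)=\int\dd\wt\nu$ for large $\sigma$. This proves the first identity and the vanishing of $h$. For large $\sigma_0$ we then get
\[
\int2\eta\dd\wt\nu=\int_0^{\sigma_0}2(c-\sigma+h)\dd\sigma+(\sigma_0-c)^2=c^2+2\int_0^\infty h.\qedhere
\]
\end{proof}

The next lemma is only used for the remainder $r^\eps$. Its proof is the duality argument which is classical for Lieb--Thirring inequalities.

\begin{lem}[Square integrable perturbations]\label{lem:LT}
For $r\in L^2(\T)$, we have $\eps\|R(z)T_rR(z)\|_{\rm tr}\le C_z\|r\|$.
\end{lem}

\begin{proof}
Let $\rho_N=\eps\sum_{n<N}|f_n|^2$ and $w=\rho_N-\eps N$, which has zero mean. We apply~\eqref{eq:trace} to $w$, then the variational principle for the sum of the $N$ largest eigenvalues of $A_w$:
\[
\tfrac12\|w\|^2\ge\eps\sum_{n<N}\big(\langle A_wf_n|f_n\rangle+n\eps\big)
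=\eps\sum_{n<N}h_n+\int_\T(w-u+c)\rho_N\ge\|w\|^2-\|u-c\|\|w\|.
\]
Therefore $\|\rho_N\|\le\eps N+2\|u\|$. By~\eqref{eq:trace}, we also have $|z-\eta_n|^{-1}\le C_z(1+\eps n)^{-1}$. Summing over dyadic ranges of $\eps n$, we see that $\rho:=\eps\sum_n|f_n|^2/|z-\eta_n|^2$ satisfies $\|\rho\|\le C_z$. Finally,
\[
\eps\|R(z)T_rR(z)\|_{\rm tr}\le\eps\big\||r|^{1/2}R(\bar z)\big\|_{\rm HS}\big\||r|^{1/2}R(z)\big\|_{\rm HS}=\int_\T|r|\rho.\qedhere
\]
\end{proof}

\subsection{Localization}

We call an $\eps$-dependent operator \emph{negligible} if it is the sum of an operator of norm $O(\eps)$ and an operator of trace norm $O(1)$. By~\eqref{eq:mass}, a product of uniformly bounded operators which contains one negligible factor and two resolvents has trace norm $O(1)$. Its contribution to $\eps\Tr$ is thus $O(\eps)$.

\begin{lem}[Products of Toeplitz operators]\label{lem:toeplitz}
Let $a\in\cC^\infty(\T)$ and $v\in L^2(\T)$. The operators
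\[
T_{av}-T_aT_v,\qquad \partial_x(T_{av}-T_aT_v),\qquad T_{av}-T_vT_a,\qquad (T_{av}-T_vT_a)\partial_x
\]
extend to operators of trace norm at most $C_a\|v\|$. If two potentials satisfy $au=aw$, then $A_uT_a-T_aA_w$ is negligible. In particular, $[A_u,T_a]$ is negligible.
\end{lem}

\begin{proof}
We have $T_{av}-T_aT_v=\Pi a(\mathrm{Id}-\Pi)v$. For $a=e^{i\ell x}$, this operator vanishes if $\ell\le0$. If $\ell>0$, it is
\[
f\mapsto\sum_{j=0}^{\ell-1}\langle vf|e^{i(j-\ell)x}\rangle e^{ijx}.
\]
Its trace norm is at most $\ell\|v\|$, and at most $\ell^2\|v\|$ after composition with $\partial_x$ on the left. We sum over the Fourier series of $a$, and take adjoints to get the last two bounds. When $au=aw$,
\[
A_uT_a-T_aA_w=(T_uT_a-T_{au})+(T_{aw}-T_aT_w)-\eps T_{Da}.\qedhere
\]
\end{proof}

We will use the test functions
\[
\varphi_z(\eta):=\frac1{(1+\eta^2)(z-\eta)},\quad z\in\C\setminus\R,
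\qquad\text{for which}\qquad \varphi_z(A)=R(i)R(-i)R(z).
\]
Recall the Helffer--Sj\"ostrand formula~\cite[Chapter~8]{DS}. Every $\psi\in\cC^\infty_c(\R)$ has an extension $\psi^\sharp\in\cC_c^\infty(\C)$ such that $\bar\partial\psi^\sharp$ vanishes to infinite order on $\R$, and
\begin{equation}\label{eq:HS}
\psi(\eta)=-\frac1\pi\int_\C\frac{\bar\partial\psi^\sharp(z)}{z-\eta}\dd\Re z\dd\Im z.
\end{equation}
Applied to $(1+\eta^2)\varphi$, it shows that every $\varphi\in\cC_c^\infty(\R)$ is a superposition of the $\varphi_z$.

Let $I$ be an open arc of length $2\pi/M$, where $M\ge1$ is an integer. We denote by $v_I$ the $2\pi/M$-periodic function which equals $v$ on $I$, so that $\|v_I\|^2=M\int_Iv^2$.

\begin{prop}[Properties of limit densities]\label{prop:static}
Let $v^\eps$ be bounded in $L^2(\T)$, with $\chi^\eps[v^\eps]\to\chi$.
\begin{enumerate}
\item (Exclusion principle) The measure $\chi$ is a function with values in $[0,1]$.
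\item (Periodization) For every arc $I$ as above, the counting measures of $v_I^\eps$ converge to the function $\chi_I(\eta):=M\int_I\chi(x,\eta)\dd x$.
\item (Moments) If $\chi$ is admissible, then $v^\eps\rightharpoonup\int\wt\chi\dd\eta$, and for every such arc,
\[
\liminf\int_I(v^\eps)^2\dd x\ge\int_I\int_\R2\eta\wt\chi\dd\eta\dd x.
\]
\item (Weyl law) If $v^\eps\to v$ in $L^2(\T)$, then $\chi=\un_{\eta<v(x)}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\chi'$ be a limit point of $\chi^\eps[v^\eps_I]$, and let $a\in\cC_c^\infty(I)$. With $u=v^\eps$ and $w=v_I^\eps$, Lemma~\ref{lem:toeplitz} shows that
\[
R_u(z)T_a-T_aR_w(z)=R_u(z)(A_uT_a-T_aA_w)R_w(z)
\]
has trace norm $O(1)$. The same then holds for $\varphi_z(A_u)T_a-T_a\varphi_z(A_w)$. We take $\eps\Tr$ and deduce that $\chi'=\chi$ on $I\times\R$.

The measure $\chi'$ is invariant under translation by $2\pi/M$. By~\eqref{eq:mass}, for every open interval $J$,
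\[
M\chi(I\times J)\le\chi'(\T\times J)\le|J|.
\]
Since $M$, the position of $I$ and $J$ are arbitrary, point~1 follows. Point~1 also applies to $\chi'$, which therefore gives no mass to $\partial I\times\R$. Hence the marginal of $\chi'$ is $\chi_I$, which is point~2.

Point~3 follows from Lemma~\ref{lem:counting} applied to $v_I^\eps$, since the indicator functions of the arcs $I$ span a dense subspace of $L^2(\T)$. In the setting of point~4, let $c_I=M\int_Iv$. The same lemma gives, for $\varphi\in\cC_c^1(\R)$,
\[
\Big|\int_\R\varphi\chi_I\dd\eta-\int_{-\infty}^{c_I}\varphi\dd\eta\Big|\le\|\varphi'\|_{L^\infty}\int_0^\infty h\le\|\varphi'\|_{L^\infty}\frac M2\int_I(v-c_I)^2.
\]
We conclude by shrinking $I$ to a point and using the Lebesgue differentiation theorem.
\end{proof}

\section{The kinetic equation}\label{sec:kinetic}

Let $u^\eps$ be a family of solutions. We write $F^\eps=V+K*u^\eps$ and $\chi^\eps(t)=\chi^\eps[u^\eps(t)]$. The identity
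\begin{equation}\label{eq:energy}
\frac{\dd}{\dd t}\|u^\eps\|^2=2\int_\T(F^\eps+r^\eps)u^\eps-\int_\T(\partial_xb)(u^\eps)^2
\end{equation}
and~\eqref{eq:hyp} show that $\|u^\eps(t)\|$ is bounded uniformly in $\eps$ and $t$. Convolution by $K$ is compact from $L^2(\T)$ to $\cC(\T)$, so the functions $F^\eps(t)$ stay in a compact subset of $\cC(\T)$.

\subsection{Evolution of the local density}

Let $S$ be the multiplication by $e^{ix}$ on $L^2_+$. For smooth real $u$, the operator $B=i(T_{|D|u}-\eps^{-1}T_u^2)$ is bounded and skew-adjoint. We need the Lax pair identity and the commutator identity from~\cite{Gerard1}, see also~\cite{GK}. After scaling, they read
\begin{equation}\label{eq:lax}
T_{\partial_x(\eps|D|u-u^2)}=[B,A],\qquad [S^*,B]=-i(2A-\eps)S^*+\frac i\eps[A^2,S^*].
\end{equation}

\begin{prop}[Approximate transport]\label{prop:transport}
Let $a$ be a trigonometric polynomial and $\varphi=\varphi_z$. Uniformly for $t\in[0,T]$, as $\eps\to0$,
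\[
\frac{\dd}{\dd t}\iint a\varphi\dd\chi^\eps(t)=\iint\Big((2\eta+b)a'\varphi+(F^\eps-\eta\partial_xb)a\varphi'\Big)\dd\chi^\eps(t)+o(1)+O(\|r^\eps(t)\|).
\]
\end{prop}

\begin{proof}
We drop the superscript $\eps$ and write $b'=\partial_xb$. We have $T_{\partial_x(bu)}=\partial_xT_{bu}-T_{bu}\partial_x$. By Lemma~\ref{lem:toeplitz}, up to a negligible operator, this equals
\[
\partial_xT_bT_u-T_uT_b\partial_x=\partial_xT_bA-AT_b\partial_x=[T_b\partial_x,A]+T_{b'}A.
\]
The first equality uses $T_u=A+\eps D$ and $\partial_xT_bD=DT_b\partial_x$. Equation~\eqref{eq:bo} thus becomes
\begin{equation}\label{eq:Adot}
\partial_tA=[B,A]-[T_b\partial_x,A]+(T_F-T_{b'}A)+T_r+Z,
\end{equation}
where $Z$ is negligible. Write $\varphi(A)=R_1R_2R_3$ as a product of three resolvents. The derivative that we want to compute is $\Lambda(\partial_tA)$, where
\[
\Lambda(X):=\eps\sum_{j=1}^3\Tr\big(T_aR_1\cdots R_jXR_j\cdots R_3\big).
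\]
We have $\Lambda(Z)=O(\eps)$, and $\Lambda(T_r)=O(\|r\|)$ by Lemma~\ref{lem:LT}. For $X=B$ or $X=T_b\partial_x$, the operators $X\varphi(A)$ and $\varphi(A)X$ are of trace class, and
\begin{equation}\label{eq:comm}
\Lambda([X,A])=\eps\Tr\big(T_a[X,\varphi(A)]\big)=\eps\sum_n\varphi(\eta_n)\langle[T_a,X]f_n|f_n\rangle.
\end{equation}
It remains to treat the first three terms of~\eqref{eq:Adot}.

$\bullet$ For the first one, by linearity and conjugation we may assume that $a=e^{-i\ell x}$ with $\ell\ge0$. Then $T_a=(S^*)^\ell$, and~\eqref{eq:lax} gives
\[
[T_a,B]=-i\sum_{j=0}^{\ell-1}(S^*)^j(2A-\eps)(S^*)^{\ell-j}+\frac i\eps[A^2,T_a].
\]
The last commutator has zero diagonal in the basis $(f_n)$, which consists of smooth functions. It therefore does not contribute to~\eqref{eq:comm}. By Lemma~\ref{lem:toeplitz}, the remaining part is $2T_{a'}A$ up to a negligible operator. Hence
\[
\Lambda([B,A])=\iint2\eta a'\varphi\dd\chi^\eps+O(\eps).
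\]

$\bullet$ The operator $[T_b\partial_x,T_a]=T_bT_{a'}+[T_b,T_a]\partial_x$ equals $T_{ba'}$ up to a negligible operator, again by Lemma~\ref{lem:toeplitz}. Hence
\[
-\Lambda([T_b\partial_x,A])=\iint ba'\varphi\dd\chi^\eps+O(\eps).
\]

$\bullet$ Let $g$ be smooth and $p\in\{0,1\}$. The operators $[R_j,T_g]=R_j[A,T_g]R_j$ and $T_aT_g-T_{ag}$ have trace norm $O(1)$, and $A^pR_j$ is uniformly bounded. We may therefore move $T_g$ next to $T_a$ in each term of $\Lambda(T_gA^p)$. The remaining products of resolvents add up to $\varphi'(A)$, so
\[
\Lambda(T_gA^p)=\eps\Tr\big(T_{ag}A^p\varphi'(A)\big)+O(\eps)=\iint ag\,\eta^p\varphi'\dd\chi^\eps+O(\eps).
\]
We apply this to $g=b'$ and $p=1$. For $p=0$, both $\Lambda(T_g)$ and the integral are $O(\|g\|_{L^\infty})$ by~\eqref{eq:mass}. The formula then holds with an error $o(1)$, uniformly for $g$ in a compact subset of $\cC(\T)$. We apply it to $g=F$.
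\end{proof}

\subsection{Convergence to the Vlasov system}

We first check uniqueness for the limit system. We compare the characteristics of two solutions, as is usual for Vlasov equations~\cite{Dobrushin}.

\begin{lem}[Uniqueness]\label{lem:unique}
A solution to the Vlasov system is transported by the flow of~\eqref{eq:char}, which is locally bi-Lipschitz and preserves area. It is determined by its initial value.
\end{lem}

\begin{proof}
The function $\bar u$ is bounded and $K'$ is a finite measure, so $K*\bar u$ is Lipschitz in $x$, uniformly in $t$. The vector field in~\eqref{eq:char} is thus locally Lipschitz in $(x,\eta)$, divergence free, and $O(1+|\eta|)$. This proves the first claim.

Consider two solutions $\chi^1,\chi^2$ with the same initial value $\chi_0$, and their flows $X^1_t,X^2_t$. Choose $\psi\in\cC_c^\infty(\R)$ such that $\psi(\eta)=1$ on the supports of all the $\wt\chi^{\,i}(t)$. Let $Q$ be a compact set containing all the points whose trajectory, for either flow, meets $\T\times\operatorname{supp}\psi$. Set $d(t)=\sup_Q|X_t^1-X_t^2|$. For fixed $x$, let $\Theta(x',\eta)=K(x-x')\psi(\eta)$. Then
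\[
K*(\bar u^1-\bar u^2)(t,x)=\iint_Q(\Theta\circ X_t^1-\Theta\circ X^2_t)\chi_0.
\]
Since $X^1_t$ preserves area, the right-hand side is bounded by the integral over $X_t^1(Q)$ of the oscillation of $\Theta$ on balls of radius $d(t)$. The oscillation of $K$ on an arc is at most the $|K'|$-measure of this arc. By Fubini's theorem, the integral is at most $Cd(t)$. The characteristic equations now give $d(t)\le C\int_0^td$. Hence $d=0$, and $\chi^1=\chi^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kinetic}]
The Fourier coefficients of $u^\eps(t)$ and the quantities $\iint a\varphi_z\dd\chi^\eps(t)$ have time derivatives of size $O(1+\|r^\eps(t)\|)$. Moreover, the measures $\chi^\eps(t)/(1+\eta^2)$ have bounded mass, and the functions $a(x)/(z-\eta)$ span a dense subspace of $\cC_0(\T\times\R)$. By~\eqref{eq:hyp} and Ascoli's theorem, along a subsequence, $u^\eps(t)\rightharpoonup u(t)$ and $\chi^\eps(t)\to\chi(t)$ uniformly in $t$, with weakly continuous limits. Then $F^\eps$ converges uniformly to $F=V+K*u$.

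Proposition~\ref{prop:static} gives $0\le\chi\le1$. We pass to the limit in Proposition~\ref{prop:transport} and superpose the test functions by~\eqref{eq:HS}. We obtain
\begin{equation}\label{eq:div}
\partial_t\chi+\partial_x\big((2\eta+b)\chi\big)+\partial_\eta\big((F-\eta\partial_xb)\chi\big)=0.
\end{equation}

Let us show that $\chi(t)$ is admissible. The function $1-\chi$ also solves~\eqref{eq:div}. Let $m(t,\eta)\ge0$ be the integral in $x$ of either $\chi$ or $1-\chi$. Then $\partial_tm+\partial_\eta j=0$ with $|j|\le C_0(1+|\eta|)m$. Set $\ell(\eta)=\operatorname{sgn}(\eta)\log(1+|\eta|)$. For every $\ell_0\in\R$, the quantity
\[
\int_\R\big(1+C_0(T-t)-|\ell(\eta)-\ell_0|\big)_+\,m(t,\eta)\dd\eta
\]
is nonincreasing in $t$. Since $\chi_0$ is admissible, we deduce that $\chi=0$ for $\eta>C$ and $\chi=1$ for $\eta<-C$, uniformly on $[0,T]$.

Point~3 of Proposition~\ref{prop:static} now gives $u=\int\wt\chi\dd\eta$. Thus $\chi$ solves the Vlasov system. By Lemma~\ref{lem:unique}, the limit does not depend on the subsequence.
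\end{proof}

Theorem~\ref{thm:weak} follows from Theorem~\ref{thm:kinetic} and point~4 of Proposition~\ref{prop:static}. To apply the rigidity theorem, we must also know that no part of the $L^2$ norm escapes to $\eta=\pm\infty$.

\begin{lem}[Convergence of the $L^2$ norm]\label{lem:norm}
In the setting of Theorem~\ref{thm:weak}, let $\cE:=\int2\eta\wt\chi\dd\eta$. Then $\|u^\eps(t)\|^2\to\int_\T\cE(t)$, uniformly for $t\in[0,T]$.
\end{lem}

\begin{proof}
The function $\wt\chi$ solves~\eqref{eq:div} with right-hand side $F\delta_{\eta=0}$. Its first two moments therefore satisfy
\[
\partial_t\bar u+\partial_x(\cE+b\bar u)=F,\qquad
\frac{\dd}{\dd t}\int_\T\cE=2\int_\T F\bar u-\int_\T(\partial_xb)\cE.
\]
Comparing the first equation with~\eqref{eq:bo}, we find that $\partial_x((u^\eps)^2-\cE)\to0$ in the sense of distributions on $(0,T)\times\T$. Since $(u^\eps)^2$ is bounded in $L^\infty_tL^1_x$, this implies
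\[
\int_0^t\int_\T(\partial_xb)\big((u^\eps)^2-\cE\big)\longrightarrow0,
\]
uniformly in $t$. We conclude by comparing the second equation with~\eqref{eq:energy}, as $\cE(0)=u_0^2$.
\end{proof}

\section{Rigidity of multi-phase waves}\label{sec:rigid}

We first study the system~\eqref{eq:system}. Then we prove Theorem~\ref{thm:rigid} when $\beta$ does not depend on $x$, and we reduce the general case to this one by periodization.

\subsection{The multi-phase profiles}

Fix $\beta$. For a rational function $\Psi$ whose finite poles are simple and among the $\beta_{2j}$, set
\[
e_j(\Psi):=\frac{\Res_{\beta_{2j}}\Psi}{\sqrt{\mu_j}}\quad(0\le j\le P),\qquad
e_j'(\Psi):=\frac{\Psi(\beta_{2j-1})}{\sqrt{\mu_j'}}\quad(1\le j\le P),
\]
and $\Psi^*(z)=\overline{\Psi(\bar z)}$. For two such functions, the finite poles of $\Psi_1\Psi_2^*/H_\beta$ are simple, and
\begin{equation}\label{eq:res}
\Res_{\beta_{2j}}\frac{\Psi_1\Psi_2^*}{H_\beta}=e_j(\Psi_1)\overline{e_j(\Psi_2)},\qquad
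\Res_{\beta_{2j-1}}\frac{\Psi_1\Psi_2^*}{H_\beta}=-e_j'(\Psi_1)\overline{e_j'(\Psi_2)}.
\end{equation}
In terms of $\Psi(z)=\sum_l\Phi_l/(z-\beta_{2l})$ and $w_j=e^{i\theta_j}$, the system~\eqref{eq:system} says that $\Psi(z)\sim1/z$ at infinity and
\begin{equation}\label{eq:cond}
e_j'(\Psi)=-w_je_j(\Psi),\qquad1\le j\le P.
\end{equation}
The last claim of the next lemma is due to Dobrokhotov and Krichever~\cite{DK}. We include a proof along their lines, in our normalization.

\begin{lem}[Properties of the profiles]\label{lem:DK}
The system~\eqref{eq:system} is invertible for every $\theta\in\T^P$, and
\begin{equation}\label{eq:Ubound}
\beta_0\le U_\beta\le\beta_0+4(\beta_{2P}-\beta_0).
\end{equation}
The function $U(s,y)=U_\beta(\theta+ky-\omega s)$ solves $\partial_sU=\partial_y(|\partial_y|U-U^2)$.
\end{lem}

\begin{proof}
We may assume that $P\ge1$. Suppose that $\Psi$ vanishes at infinity and satisfies~\eqref{eq:cond}, where we only require $|w_j|\le1$. By~\eqref{eq:res}, for real $z$,
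\begin{equation}\label{eq:quad}
\frac{|\Psi(z)|^2}{H_\beta(z)}=\frac{|e_0|^2}{z-\beta_0}+\sum_{j=1}^P|e_j|^2\Big(\frac1{z-\beta_{2j}}-\frac{|w_j|^2}{z-\beta_{2j-1}}\Big).
\end{equation}
As $z\to+\infty$, the coefficient of each $|e_j|^2$ is bounded below by a positive multiple of $z^{-2}$. If $\Psi=O(z^{-2})$, the left-hand side is $O(z^{-3})$, so $\Psi=0$. The system is therefore invertible for all $w$ in the closed polydisc. Its solution
\[
\Psi(z)=z^{-1}+\alpha z^{-2}+O(z^{-3}),\qquad\alpha=\sum_l\beta_{2l}\Phi_l,
\]
is holomorphic in $w$ near this polydisc.

From now on $|w_j|=1$. We expand~\eqref{eq:quad} at infinity, using $H_\beta=z^{-1}+c_\beta z^{-2}+O(z^{-3})$. This gives $|e_0|=1$ and $U_\beta=\beta_0+\sum_jk_j|e_j|^2$. Let $\Delta=\beta_{2P}-\beta_0$. At $z=\beta_0-\Delta$ we have $H_\beta<0$, so~\eqref{eq:quad} gives $\sum_jk_j|e_j|^2/(4\Delta^2)\le1/\Delta$. This proves~\eqref{eq:Ubound}.

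Let now $w_j=e^{i(\theta_j+k_jy-\omega_js)}$, and write $e_0=e^{i\tau(s,y)}$. By the definition of $k$ and $\omega$, the operators $\partial_y+iz$ and $\partial_s-iz^2$ preserve~\eqref{eq:cond}. Take $\Psi_1=(\partial_y+iz)\Psi$ and $\Psi_2=\Psi$ in~\eqref{eq:res}. The residues at $\beta_{2j-1}$ and $\beta_{2j}$ cancel for $j\ge1$. The residue at $\beta_0$ is $i(\partial_y\tau+\beta_0)$, and the coefficient of $1/z$ at infinity is $iU$. Hence $\partial_y\tau=U-\beta_0$.

The function $(i\partial_s+\partial_y^2+2iz\partial_y)\Psi-2i(\partial_y\alpha)\Psi$ satisfies~\eqref{eq:cond} and is $O(z^{-2})$, so it vanishes. We take its residue at $\beta_0$, divide by $\Phi_0$ and take the real part:
\[
\partial_s\tau+(\partial_y\tau)^2+2\beta_0\partial_y\tau=2\Im\partial_y\alpha.
\]
Since $\alpha$ is holomorphic in $w$ and $k_j>0$, its frequencies in $y$ are nonnegative. Thus $2\Im\partial_y\alpha=|\partial_y|U$. It remains to differentiate in $y$.
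\end{proof}

\subsection{The homogeneous case}

\begin{prop}[Rigidity for the counting measure]\label{prop:rigid}
Fix $\beta$. Assume that the counting measures of $v^\eps$ converge to $\un_{E_\beta}$, and that $\|v^\eps\|^2\to\sum_i(-1)^i\beta_i^2$. Then
\[
\int_\T\dist\big(v^\eps(x+\eps\,\cdot),\cM_\beta\big)^2\dd x\longrightarrow0.
\]
\end{prop}

\begin{proof}
We write $v=v^\eps$ and $A=A_v$. By Lemma~\ref{lem:counting}, the mean $c$ of $v$ tends to $c_\beta$. We first split the constant function into $P+1$ approximate eigenfunctions, and then we show that these almost solve~\eqref{eq:system}.

\medskip
\emph{Step 1: the spectral measure of the constant function.}
For every $N$, formula~\eqref{eq:product} can be written
\[
H(z)=\frac1{z-\eta_N}\prod_{n<N}\Big(1+\frac\eps{z-\eta_n}\Big)\prod_{n>N}\Big(1-\frac{\gamma_n}{z-\eta_n}\Big).
\]
Take $N=\lfloor\sigma_0/\eps\rfloor$ with $\sigma_0$ large. By Lemma~\ref{lem:counting}, $h_N\to0$ and $\eta_N\to\eta_*:=c_\beta-\sigma_0<\beta_0$. The last product thus tends to $1$, and for $z\notin\R$,
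\[
H(z)\longrightarrow\frac1{z-\eta_*}\exp\Big(\int_{E_\beta\cap(\eta_*,\infty)}\frac{\dd\eta}{z-\eta}\Big)=H_\beta(z).
\]
Hence the spectral measure of $A$ associated with the vector $1$ converges to the probability measure $\sum_j\mu_j\delta_{\beta_{2j}}$. Its second moment converges as well, because
\[
\|A1\|^2=\|\Pi v\|^2=\tfrac12(\|v\|^2+c^2)\longrightarrow\tfrac12\Big(\sum_i(-1)^i\beta_i^2+c_\beta^2\Big)=\sum_j\mu_j\beta_{2j}^2.
\]
The last equality comes from the expansion of~\eqref{eq:Hbeta} at infinity.

Split $\R$ into $P+1$ intervals, each containing one of the $\beta_{2j}$ in its interior. Let $g_0,\dots,g_P$ be the corresponding spectral projections of $1$. The convergence of the measure and of its second moment gives $\|(A-\beta_{2j})g_j\|\to0$. Therefore, in $L^2(\T)$,
\begin{equation}\label{eq:v}
\sum_jg_j=1,\qquad v=2\Re(A1)-c=2\Re\sum_j\beta_{2j}g_j-c_\beta+o(1),
\end{equation}
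\[
R(z)1=\Psi(z)+o(1),\qquad\Psi(z):=\sum_j\frac{g_j}{z-\beta_{2j}}.
\]
We write $e_j=e_j(\Psi)$ and $e_j'=e_j'(\Psi)$. These are functions of $x$ which depend on $\eps$ and are bounded in $L^2(\T)$.

\medskip
\emph{Step 2: comparison of $A$ and $A-\eps$.}
Let $f\otimes g$ be the operator with kernel $f(x)\overline{g(x')}$. The isometry $S$ maps $L^2_+$ onto the orthogonal of $1$, and $S^*AS=A-\eps$. The Schur complement formula gives
\[
(z-A)^{-1}-S(z-A+\eps)^{-1}S^*=\frac{R(z)1\otimes R(\bar z)1}{H(z)}.
\]
Since $|\Im H(z)|=|\Im z|\,\|R(z)1\|^2$, the right-hand side has trace norm at most $1/|\Im z|$. By Step~1, for fixed $z$, it differs by $o(1)$ in trace norm from
\[
\frac{\Psi(z)\otimes\Psi(\bar z)}{H_\beta(z)}=\sum_{j=0}^P\frac{e_j\otimes e_j}{z-\beta_{2j}}-\sum_{j=1}^P\frac{e_j'\otimes e_j'}{z-\beta_{2j-1}},
\]
where we used~\eqref{eq:res}. By~\eqref{eq:HS} and dominated convergence, for every $\psi\in\cC_c^\infty(\R)$,
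\begin{equation}\label{eq:finite}
\psi(A)-S\psi(A-\eps)S^*=\sum_{j=0}^P\psi(\beta_{2j})\,e_j\otimes e_j-\sum_{j=1}^P\psi(\beta_{2j-1})\,e_j'\otimes e_j'+o(1)
\end{equation}
in trace norm.

\medskip
\emph{Step 3: cancellation along a band.}
Fix $1\le j\le P$ and $y\in\R$. Let $\psi_j\in\cC_c^\infty(\R)$ be equal to $1$ near $[\beta_{2j-1},\beta_{2j}]$ and to $0$ near the rest of $E_\beta$. We apply~\eqref{eq:finite} to $\psi(\eta)=e^{i\eta y}\psi_j(\eta)$.

The map which sends $f\otimes g$ to the function $f(x+\eps y)\overline{g(x)}$ extends to a contraction from trace class operators to $L^1(\T)$. The image of the left-hand side of~\eqref{eq:finite} is
\begin{multline*}
\sum_n\big(\psi(\eta_n)-e^{i\eps y}\psi(\eta_n-\eps)\big)f_n(x+\eps y)\overline{f_n(x)}\\
=\sum_ne^{i\eta_ny}\big(\psi_j(\eta_n)-\psi_j(\eta_n-\eps)\big)f_n(x+\eps y)\overline{f_n(x)}.
\end{multline*}
Its $L^1$ norm is at most $C\eps$ times the number of eigenvalues within distance $\eps$ of $\operatorname{supp}\psi_j'$. This bound tends to zero, since $\operatorname{supp}\psi_j'$ is compact and disjoint from $E_\beta$. We have proven that
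\begin{equation}\label{eq:two}
e^{ik_jy}e_j(x+\eps y)\overline{e_j(x)}-e_j'(x+\eps y)\overline{e_j'(x)}\longrightarrow0\quad\text{in }L^1(\T).
\end{equation}

\medskip
\emph{Step 4: recovery of the potential.}
For $y=0$, \eqref{eq:two} gives $|e_j|-|e_j'|\to0$ in $L^2(\T)$. Hence $(g_0(x),\dots,g_P(x))$ solves~\eqref{eq:system} for some phases depending on $x$, up to an error $o(1)$ in $L^2$. The inverse of the system is bounded on $\T^P$. By~\eqref{eq:v} and~\eqref{eq:Ubound}, we get
\begin{equation}\label{eq:bounded}
\|(|v|-C)_+\|\longrightarrow0\quad\text{for some constant }C.
\end{equation}

We now show that the phases can be taken affine at scale $\eps$. Fix $Y>0$, and let $\|\cdot\|_1$ be the $L^1$ norm on $(-Y,Y)$ or on $(-Y,Y)^2$. For $x\in\T$, set
\[
p(y)=e^{ik_jy}e_j(x+\eps y),\qquad q(y)=e_j'(x+\eps y),
\]
\[
d(x)=\min_{|w|=1}\|q-wp\|_1,\qquad d_1(x)=\big\||p|-|q|\big\|_1,\qquad d_2(x)=\|p\otimes p-q\otimes q\|_1.
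\]
We know that $d_1\to0$ in $L^2(\T)$. By~\eqref{eq:two} and dominated convergence, $d_2\to0$ in $L^1(\T)$.

For each $y'$, there is a number $w(y')$ of modulus one such that, for all $y$,
\[
\big|q(y)\overline{q(y')}-p(y)\overline{p(y')}\big|=\big||q(y')|\,q(y)-w(y')|p(y')|\,p(y)\big|.
\]
Integrating in $y$ and $y'$, we get $d\|p\|_1\le d_2+d_1\|q\|_1$. Moreover $d\le\|p\|_1+\|q\|_1\le2\|p\|_1+d_1$. Thus
\[
d^2\le2d_2+2d_1\|q\|_1+d_1d.
\]
The functions $\|q\|_1$ and $d$ are bounded in $L^2(\T)$, so $d\to0$ in $L^2(\T)$.

This holds for every $j$. There is therefore a measurable $\theta^\eps:\T\to\T^P$ such that $(g_l(x+\eps y))_l$ solves~\eqref{eq:system} with phases $\theta^\eps(x)+ky$, up to an error $o(1)$ in $L^1(\T\times(-Y,Y))$. By~\eqref{eq:v},
\[
v(x+\eps y)-U_\beta(\theta^\eps(x)+ky)\longrightarrow0\quad\text{in }L^1(\T\times(-Y,Y)).
\]
By~\eqref{eq:bounded}, the convergence also holds in $L^2$. Finally, the region $|y|>Y$ contributes $O(1/Y)$ to the integral in the statement, and $Y$ is arbitrary.
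\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Divide $\T$ into $M$ equal arcs. Since $\|v^\eps\|^2\to\iint2\eta\wt\chi$, the lower bounds in point~3 of Proposition~\ref{prop:static} are limits on each of these arcs. As $M$ is arbitrary,
\begin{equation}\label{eq:local}
(v^\eps)^2\longrightarrow\int_\R2\eta\wt\chi\dd\eta\in L^\infty(\T)\quad\text{in the sense of measures.}
\end{equation}
Let $I=I_M(x')$ be the arc containing a point $x'$, and set
\[
\delta_M(x'):=\limsup_{\eps\to0}M\int_I\dist\big(v^\eps(x+\eps\,\cdot),\cM_{\beta(x')}\big)^2\dd x.
\]
By~\eqref{eq:Ubound}, the profiles $U_{\beta(x')}$ are uniformly bounded. Together with~\eqref{eq:local}, this bounds $\delta_M$ uniformly in $M$ and $x'$.

Property~\eqref{eq:local} also prevents $(v^\eps)^2$ from concentrating at the endpoints of $I$. Hence $\int_I\|(v^\eps-v^\eps_I)(x+\eps\,\cdot)\|_*^2\dd x\to0$, and
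\[
\delta_M(x')=\limsup_{\eps\to0}\int_\T\dist\big(v_I^\eps(x+\eps\,\cdot),\cM_{\beta(x')}\big)^2\dd x.
\]
As $\eps\to0$, the counting measure of $v_I^\eps$ tends to $\chi_I$, and $\|v_I^\eps\|^2\to\int2\eta(\chi_I-\un_{\eta<0})\dd\eta$. As $M\to\infty$, for almost every $x'$, these limits tend to $\un_{E_{\beta(x')}}$ and $\sum_i(-1)^i\beta_i(x')^2$, by the Lebesgue differentiation theorem. For such $x'$ we have $\delta_M(x')\to0$, since otherwise a diagonal sequence would contradict Proposition~\ref{prop:rigid}. Thus $\int_\T\delta_M\to0$.

Let $d_H$ be the Hausdorff distance between compact subsets of $L^2_*$. The triangle inequality, averaged over $x'$, and Fatou's lemma give
\begin{multline*}
\limsup_{\eps\to0}\int_\T\dist\big(v^\eps(x+\eps\,\cdot),\cM_{\beta(x)}\big)^2\dd x\\
\le2\int_\T\delta_M+2\int_\T M\int_{I_M(x')}d_H\big(\cM_{\beta(x)},\cM_{\beta(x')}\big)^2\dd x\dd x'.
\end{multline*}
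For each $P$, the map $\beta\mapsto\cM_\beta$ is continuous. Hence $x\mapsto\cM_{\beta(x)}$ is a bounded measurable map with values in a separable metric space. By Lusin's theorem, the last term tends to zero as $M\to\infty$.
\end{proof}

\section{Description of the oscillations}\label{sec:main}

The rigidity theorem describes the solution at each fixed time. We now use the equation to identify the motion of the phases on the time scale $\eps$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $t\in(0,T)$ and $Y>0$, and set $v^\eps_x(s,y)=u^\eps(t+\eps s,x+\eps y)$. By Theorem~\ref{thm:kinetic} and Lemma~\ref{lem:norm}, for every $s$, the potentials $u^\eps(t+\eps s)$ satisfy the assumptions of Theorem~\ref{thm:rigid} with the same limit $\chi(t)$. By dominated convergence in $s$,
\[
D^\eps(x):=\int_{-Y}^Y\dist\big(v_x^\eps(s),\cM_{\beta(t,x)}\big)^2\dd s\longrightarrow0\quad\text{in }L^1(\T).
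\]
Moreover, $v=v^\eps_x$ solves
\begin{equation}\label{eq:micro}
\partial_sv=\partial_y\big(|\partial_y|v-v^2-b(t+\eps s,x+\eps y)v\big)+\eps(F^\eps+r^\eps)(t+\eps s,x+\eps y).
\end{equation}
By~\eqref{eq:hyp}, the norm of the last term in $L^1((-Y,Y),L^2_*)$ tends to zero in $L^1(\T)$. Along a subsequence, both this norm and $D^\eps(x)$ tend to zero for almost every $x$. Fix such an $x$, and write $\beta=\beta(t,x)$ and $b=b(t,x)$.

$\bullet$ We first prove compactness. Let $\zeta\in\cC_c^\infty(\R)$. Since $\partial_y|\partial_y|\zeta=O(|y|^{-3})$, equation~\eqref{eq:micro} shows that $s\mapsto\int v^\eps_x(s,y)\zeta(y)\dd y$ is bounded in $W^{1,1}(-Y,Y)$. Along a further subsequence, these functions converge pointwise for a countable dense set of $\zeta$, and $\dist(v_x^\eps(s),\cM_\beta)\to0$ for almost every $s$. As $\cM_\beta$ is compact, $v_x^\eps(s)$ converges in $L^2_*$ to some $v(s)\in\cM_\beta$ for almost every $s$. Since $D^\eps(x)\to0$, the convergence holds in $L^2((-Y,Y),L^2_*)$. We can then pass to the limit in~\eqref{eq:micro}:
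\begin{equation}\label{eq:limit}
\partial_sv=\partial_y(|\partial_y|v-v^2-bv).
\end{equation}

$\bullet$ We now identify $v$. Because $v(s)\in\cM_\beta$, the derivatives in $y$ of $v$ and of $|\partial_y|v$ of every order are bounded. By~\eqref{eq:limit}, $v$ is smooth with bounded derivatives, and $v(s)\in\cM_\beta$ for every $s$. Write $v(0,y)=U_\beta(\theta+ky)$. By Lemma~\ref{lem:DK}, the function $U=U_\beta(\theta+k(y-bs)-\omega s)$ also solves~\eqref{eq:limit}.

For each $s$, the functions $v$ and $U$ are smooth and quasi-periodic in $y$. Let $\mathfrak m$ denote the mean value over $y\in\R$. The operators $\partial_y$ and $\partial_y|\partial_y|$ are skew-symmetric for $\mathfrak m$, so
\[
\frac{\dd}{\dd s}\mathfrak m\big((v-U)^2\big)=-\mathfrak m\big((v-U)^2\,\partial_y(v+U)\big).
\]
Gr\"onwall's lemma gives $\mathfrak m((v-U)^2)=0$. By quasi-periodicity, $v=U$.

Every limit point of $v_x^\eps$ thus has the required form. Hence the infimum in the statement tends to zero for almost every $x$ along the first subsequence. It is bounded by $C_Y(1+D^\eps(x))$, so it also tends to zero in $L^1(\T)$. Since this argument applies to any sequence $\eps\to0$, the theorem follows.
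\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:young}]
Theorem~\ref{thm:rigid} and~\eqref{eq:Ubound} give $\|(|u^\eps(t)|-C)_+\|\to0$ for some $C$. The convergence~\eqref{eq:local} therefore holds weakly in $L^1(\T)$. On the set $\{P=0\}$, we have both $u^\eps(t)\rightharpoonup\beta_0$ and $u^\eps(t)^2\rightharpoonup\beta_0^2$, so the convergence is strong there.

Let $\zeta$ be a bounded measurable function with compact support in $(0,T)\times\T$, which vanishes at resonant points. By continuity of translations in $L^1$, for fixed $Y$,
\[
\iint\zeta\,G(u^\eps)=\iint\frac{\zeta(t,x)}{4Y^2}\int_{-Y}^Y\!\int_{-Y}^YG\big(u^\eps(t+\eps s,x+\eps y)\big)\dd y\dd s\dd x\dd t+o(1).
\]
By Theorem~\ref{thm:main}, we may replace $u^\eps$ on the right by the multi-phase wave, with a phase $\theta$ depending on $(\eps,t,x)$. At a non-resonant point, Weyl's equidistribution theorem shows that the resulting average tends to $\int_{\T^P}G(U_\beta)$ as $Y\to\infty$, uniformly in $\theta$. We let $\eps\to0$ and then $Y\to\infty$.
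\end{proof}

\appendix
\section{Existence of smooth solutions}\label{app}

We fix $\eps$ and check that smooth solutions exist on $[0,T]$. We assume that $r^\eps$ is the sum of a given function in $\cC([0,T],\cC^\infty(\T))$ and of a Fourier multiplier with bounded symbol applied to $u$. This covers all the examples of the introduction. Constants may now depend on $\eps$.

The classical energy method gives a unique local smooth solution, which continues as long as $\mathcal N:=1+\|u\|_{H^2}$ stays bounded. By~\eqref{eq:energy}, $\|u\|$ stays bounded. Interpolation then gives $\|u\|_{L^\infty}\le C\mathcal N^{1/4}$ and $\|\partial_xu\|\le C\mathcal N^{1/2}$. Consider
\[
Q(u):=A_u^31=\eps^2D^2\Pi u-\eps DT_u\Pi u-\eps T_uD\Pi u+T_u^2\Pi u.
\]
The nonlinear terms are $O(\mathcal N^{3/4})$ in $L^2$, so $1+\|Q(u)\|$ is comparable to $\mathcal N$. The quantity $\|Q(u)\|^2$ is a moment of the spectral measure of $1$. By~\eqref{eq:product}, it only depends on the Lax eigenvalues. The Benjamin--Ono part of the equation therefore does not contribute to its time derivative.

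The other terms of the equation are $-b\partial_xu$ and $g=V+K*u+r^\eps-u\partial_xb$. Since $\|g\|\le C$ and $\|g\|_{H^2}\le C\mathcal N$, we have $\|\mathrm dQ(u)g\|\le C\mathcal N$. The operator $b\partial_x$ is a derivation, its commutator with $\partial_x$ has order one, and its commutator with $\Pi$ is smoothing. Hence
\[
\|\mathrm dQ(u)(b\partial_xu)-b\partial_xQ(u)\|\le C\mathcal N.
\]
Finally, $2\Re\langle b\partial_xQ|Q\rangle=-\int_\T(\partial_xb)|Q|^2$. We obtain $\frac{\dd}{\dd t}\|Q(u)\|^2\le C(1+\|Q(u)\|^2)$, so $\mathcal N$ stays bounded on $[0,T]$.

\begin{thebibliography}{99}
\small

\bibitem{BGGM} E.~Blackstone, L.~Gassot, P.~G\'erard and P.~D.~Miller. The Benjamin--Ono equation in the zero-dispersion limit for rational initial data: generation of dispersive shock waves. arXiv:2410.17405.

\bibitem{BMM} E.~Blackstone, P.~D.~Miller and M.~D.~Mitchell. Universality in the small-dispersion limit of the Benjamin--Ono equation. arXiv:2410.21581.

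\bibitem{BKMC} V.~B.~Bulchandani, M.~Kulkarni, J.~E.~Moore and X.~Cao. Quasiparticle kinetic theory for Calogero particles. \emph{J. Phys. A} 54 (2021).

\bibitem{Chen} X.~Chen. Explicit formula for the Benjamin--Ono equation with square integrable and real valued initial data and applications to the zero dispersion limit. \emph{Pure Appl. Anal.} 7 (2025).

\bibitem{DVZ} P.~Deift, S.~Venakides and X.~Zhou. New results in small dispersion KdV by an extension of the steepest descent method for Riemann--Hilbert problems. \emph{Int. Math. Res. Not.} (1997).

\bibitem{DS} M.~Dimassi and J.~Sj\"ostrand. \emph{Spectral Asymptotics in the Semi-Classical Limit}. Cambridge University Press, 1999.

\bibitem{DK} S.~Yu.~Dobrokhotov and I.~M.~Krichever. Multi-phase solutions of the Benjamin--Ono equation and their averaging. \emph{Math. Notes} 49 (1991).

\bibitem{Dobrushin} R.~L.~Dobrushin. Vlasov equations. \emph{Funct. Anal. Appl.} 13 (1979).

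\bibitem{DY} B.~Doyon and T.~Yoshimura. A note on generalized hydrodynamics: inhomogeneous fields and other concepts. \emph{SciPost Phys.} 2 (2017).

\bibitem{ENS} G.~A.~El, L.~T.~K.~Nguyen and N.~F.~Smyth. Dispersive shock waves in systems with nonlocal dispersion of Benjamin--Ono type. \emph{Nonlinearity} 31 (2018).

\bibitem{Gassot1} L.~Gassot. Zero-dispersion limit for the Benjamin--Ono equation on the torus with bell shaped initial data. \emph{Comm. Math. Phys.} 401 (2023).

\bibitem{Gassot2} L.~Gassot. Lax eigenvalues in the zero-dispersion limit for the Benjamin--Ono equation on the torus. \emph{SIAM J. Math. Anal.} 55 (2023).

\bibitem{GGM} L.~Gassot, P.~G\'erard and P.~D.~Miller. An explicit formula for the solution of the Benjamin--Ono equation and its applications. arXiv:2610.00770.

\bibitem{Gerard1} P.~G\'erard. An explicit formula for the Benjamin--Ono equation. \emph{Tunis. J. Math.} 5 (2023).

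\bibitem{Gerard2} P.~G\'erard. The zero dispersion limit for the Benjamin--Ono equation on the line. arXiv:2307.12768.

\bibitem{GH} P.~G\'erard and J.~He. An explicit formula for the Benjamin--Ono hierarchy with applications to traveling waves and zero-dispersion limits. arXiv:2604.20464.

\bibitem{GK} P.~G\'erard and T.~Kappeler. On the integrability of the Benjamin--Ono equation on the torus. \emph{Comm. Pure Appl. Math.} 74 (2021).

\bibitem{Grimshaw} R.~Grimshaw. Evolution equations for weakly nonlinear, long internal waves in a rotating fluid. \emph{Stud. Appl. Math.} 73 (1985).

\bibitem{LL} P.~D.~Lax and C.~D.~Levermore. The small dispersion limit of the Korteweg--de Vries equation, I--III. \emph{Comm. Pure Appl. Math.} 36 (1983).

\bibitem{LP} P.-L.~Lions and T.~Paul. Sur les mesures de Wigner. \emph{Rev. Mat. Iberoamericana} 9 (1993).

\bibitem{Maehlen} O.~M{\ae}hlen. The zero-dispersion limit for the Benjamin--Ono equation on the circle. arXiv:2509.14134.

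\bibitem{MSKK} Y.~Matsuno, V.~S.~Shchesnovich, A.~M.~Kamchatnov and R.~A.~Kraenkel. Whitham method for the Benjamin--Ono--Burgers equation and dispersive shocks. \emph{Phys. Rev. E} 75 (2007).

\bibitem{MX} P.~D.~Miller and Z.~Xu. On the zero-dispersion limit of the Benjamin--Ono Cauchy problem for positive initial data. \emph{Comm. Pure Appl. Math.} 64 (2011).

\bibitem{Smith} R.~Smith. Nonlinear Kelvin and continental-shelf waves. \emph{J. Fluid Mech.} 52 (1972).

\bibitem{Whitham} G.~B.~Whitham. \emph{Linear and Nonlinear Waves}. Wiley, 1974.

\end{thebibliography}
\end{document}
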